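\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\it #1:}}
\def\Ga{\Gamma}\def\ga{\gamma}\def\eps{\varepsilon}
\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}
\def\fg{{\mathfrak g}}\def\fk{{\mathfrak k}}\def\fp{{\mathfrak p}}
\def\fa{{\mathfrak a}}\def\fm{{\mathfrak m}}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\T{{\mathcal T}}\def\H{{\mathcal H}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\End}{End}

\begin{document}

\title{Operator-algebraic superrigidity without unitarity}
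\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Ga$ be a lattice in a simply connected simple real algebraic group $G$ of real rank at least two, for instance $\Ga=SL_n(\ZZ)$ with $n\geq3$. Let $M$ be a von Neumann algebra with a faithful normal tracial state. We prove that every homomorphism from $\Ga$ to the group of invertible elements of $M$ is conjugate, by an operator affiliated with $M$, to a product $\rho\sigma$, where
\begin{itemize}
\item[(i)] $\rho$ extends to $G$ and spans a finite dimensional algebra, and
\item[(ii)] $\sigma$ is a unitary representation commuting with $\rho$.
\end{itemize}
For matrix algebras this is Margulis' superrigidity theorem. Together with character rigidity, it classifies the representations of $\Ga$ which generate a finite factor, unitary or not.

The same proof describes the Hilbert space representations of a cocompact lattice which are unitary up to Hilbert--Schmidt operators.
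\end{abstract}

\section{Introduction}

Margulis' superrigidity theorem describes the finite dimensional complex representations of a lattice $\Ga$ in a simple Lie group $G$ of higher rank. Each of them is the product of a representation of $G$ and of a unitarizable representation commuting with it \cite{Marg}. Zimmer extended this to cocycles \cite{Zimm}, and Corlette to the groups $Sp(n,1)$ and $F_4^{-20}$ \cite{Corl92}.

Connes asked for a version in which matrix algebras are replaced by finite factors (see \cite[page 86]{Jones}). Bekka \cite{Bekka} gave one for $SL_n(\ZZ)$, $n\geq3$. He showed that a unitary representation generating a finite factor is either finite dimensional or, up to the centre, the regular representation. This has since been proved for many other lattices \cite{Pete,BoHo,BBHP,DGGHL}.

The two theorems treat complementary situations. Margulis' theorem is about the non-unitary part of a representation, in finite dimension. Bekka's theorem allows infinite dimension, but only unitary operators. We prove a superrigidity theorem which allows both.

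Throughout the paper, $G$ is the group of real points of a simply connected semisimple real algebraic group. We assume that $G$ has Property (T) and no compact factor. Thus each simple factor is non-compact and is not locally isomorphic to $SO(n,1)$ or $SU(n,1)$. We let $\Ga$ be a lattice in $G$ such that
\begin{center}
$\Ga$ is cocompact, \quad or \quad $\Ga$ is irreducible and $\RR\text{-rank}(G)\geq2$.
\end{center}
For a von Neumann algebra $M$, let $GL(M)$ and $U(M)$ be its groups of invertible and of unitary elements. If $M$ is finite, the closed densely defined operators affiliated with $M$ form a $*$-algebra $L^0(M)$.

\begin{theorem}\label{Main}
Let $M$ be a von Neumann algebra with a faithful normal tracial state, and let $\p i:\Ga\to GL(M)$ be any homomorphism. There exist
\begin{itemize}
\item[(i)] an invertible element $T$ of $L^0(M)$,
\item[(ii)] a continuous homomorphism $\rho:G\to GL(M)$ whose image spans a finite dimensional $*$-subalgebra of $M$, and
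\item[(iii)] a homomorphism $\sigma:\Ga\to U(M)$ whose image commutes with $\rho(G)$,
\end{itemize}
such that
$$T\pi(\ga)T^{-1}=\rho(\ga)\sigma(\ga)\qquad\text{for all}\quad\ga\in\Ga.$$
\end{theorem}

No irreducibility, complete reducibility or growth condition is imposed on $\pi$. For $M=M_d(\CC)$, the theorem is the archimedean superrigidity of Margulis and Corlette.

The unitary part $\sigma$ is described by character rigidity. In this way the unitarity assumption can be removed from \cite[Theorem 1]{Bekka}. Let $Z(\Ga)$ be the centre of $\Ga$, and let $L(\Ga)$ be the von Neumann algebra generated by the regular representation $\lambda_\Ga$. For a character $\chi$ of $Z(\Ga)$, let $p_\chi\in L(\Ga)$ be the corresponding central projection.

\begin{corollary}\label{Cor-Factor}
Assume that $\Ga$ is irreducible and that all simple factors of $G$ have real rank at least two. Let $M$ be a finite factor, and let $\pi:\Ga\to GL(M)$ be a homomorphism whose image spans a strongly dense subspace of $M$. Then either
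\begin{itemize}
\item[(i)] $M$ is finite dimensional, or
\item[(ii)] $M\cong\End(V)\otimes L(\Ga)p_\chi$ and $\pi$ is conjugate in $L^0(M)$ to $\rho\otimes\lambda_\Ga p_\chi$, for a finite dimensional irreducible representation $(\rho,V)$ of $G$ and a character $\chi$ of $Z(\Ga)$.
\end{itemize}
\end{corollary}

The classification of characters extends in the same way.

\begin{corollary}\label{Cor-Trace}
Let $\Ga$ be as in Corollary~\ref{Cor-Factor}. Let $A$ be a unital $C^*$-algebra with a tracial state $\tau$, and let $\pi$ be a homomorphism from $\Ga$ to the invertible elements of $A$. There are countably many finite dimensional representations $\pi_j$ of $\Ga$ and numbers $c_j\geq0$, with $\sum_jc_j\leq1$, such that
$$\tau(\pi(\ga))=\sum_jc_j\frac{\tr\pi_j(\ga)}{\dim\pi_j}\qquad\text{for all}\quad\ga\in\Ga\setminus Z(\Ga).$$
\end{corollary}

Applied to crossed products, Theorem~\ref{Main} gives superrigidity for bounded cocycles with values in a finite von Neumann algebra (Corollary~\ref{Cor-Cocycle}). For matrix valued cocycles, this is Zimmer's theorem in the form given in \cite{FiMa}.

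\begin{remark}
(i) The operator $T$ cannot in general be chosen in $GL(M)$. Let $\Ga$ act ergodically on a non-atomic probability space $\Omega$, preserving the measure, and let $M=L^\infty(\Omega)\rtimes\Ga$. Take sets $\Omega_n$ of positive, very rapidly decreasing measure. Put $\varphi=\sup_n(n-\mathrm{dist}(\cdot,\Omega_n))_+$, with the word distance along orbits. Then $\varphi$ is finite and unbounded, and $\pi(\ga)=e^{-\varphi}u_\ga e^{\varphi}$ lies in $GL(M)$. The set $\pi(\Ga)$ is bounded in measure, which forces $\rho$ to be trivial. However, it is not bounded in norm.

\noindent (ii) Some rigidity assumption on $G$ is needed: a lattice which maps onto $\ZZ$ has unbounded one-dimensional representations. We do not treat products with factors $SO(n,1)$ or $SU(n,1)$, nor non-uniform lattices of rank one.
\end{remark}

There is also a version for semi-finite traces.

\begin{theorem}\label{Semi}
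Assume that $\Ga$ is cocompact. Let $M$ be a von Neumann algebra with a faithful normal semi-finite trace $\tau$. Let $\pi:\Ga\to GL(M)$ be a homomorphism with $\pi(\ga)^*\pi(\ga)-1\in L^2(M,\tau)$ for all $\ga\in\Ga$. Then the conclusion of Theorem~\ref{Main} holds, with $T$ and $T^{-1}$ $\tau$-measurable. Moreover, $\rho$ is trivial on the complement of a projection of finite trace.

In particular, a representation $\pi$ of $\Ga$ on a Hilbert space for which all $\pi(\ga)^*\pi(\ga)-1$ are Hilbert--Schmidt is similar to the direct sum of a unitary representation and a finite dimensional one.
\end{theorem}

Several special cases were known. Apart from the theorems of Margulis, Corlette and Zimmer, uniformly bounded subgroups of a finite von Neumann algebra are unitarizable \cite{VaZs}. The representations in the last sentence of Theorem~\ref{Semi} act on a symmetric space of infinite dimension and infinite rank. The study of such spaces was proposed by Gromov \cite[\S6]{Grom93}, and Duchesne \cite{Duch} proved superrigidity for those of finite rank. The positive invertible elements of a tracial von Neumann algebra form a non-positively curved space, which Bowen, Hayes and Lin \cite{BHL} used to prove a multiplicative ergodic theorem. Harmonic map methods apply to such spaces \cite{KoSc,Grom03}, but in general they produce a map into a limit space, which does not determine $\pi$. The work closest in method to ours is that of Fisher and Hitchman \cite{FiHi}, who use a heat flow to study matrix valued cocycles. To our knowledge, Theorem~\ref{Main} is new for $SL_3(\ZZ)$.

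Our proof follows the harmonic map approach to superrigidity \cite{Corl92,MSY,JoYa}. We deform an equivariant family of inner products by the heat flow of Donaldson and Corlette \cite{Dona,Corl88}. The difficulty is convergence. There is no compactness, and along the flow we have no uniform bound for the operator norm of the derivative. The new ingredient is an integrality estimate. The weights of a finite dimensional representation of $SL_2(\RR)$ are integers, and we show that the derivative of an almost harmonic metric has almost integral spectrum, with a universal bound in $L^2$. This implies that the distance covered by the flow is controlled by the energy it dissipates.

The paper is arranged as follows. Section~\ref{S:Metrics} sets up the calculus of metrics, and Section~\ref{S:Mats} contains the form of Matsushima's inequality which we need. Theorem~\ref{Main} is proved in Sections~\ref{S:Integral}, \ref{S:Flow} and \ref{S:Limit}. The corollaries are deduced in Section~\ref{S:Cor}, and the proof of Theorem~\ref{Semi} is completed in Section~\ref{S:Semi}.

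\section{Measurable operators and metrics}\label{S:Metrics}

We treat Theorems~\ref{Main} and \ref{Semi} together. So $\tau$ is a faithful normal semi-finite trace on $M$, and either $\tau(1)=1$ or the assumptions of Theorem~\ref{Semi} hold. Let $\fm=M\cap L^2(M,\tau)$, with the norm $\|a\|_\fm=\max(\|a\|,\tau(a^*a)^{1/2})$. This is an ideal of $M$, and $\fm=M$ if $\tau(1)=1$. We write $a^{-*}$ for $(a^{-1})^*$.

The $\tau$-measurable operators form a complete metrizable topological $*$-algebra $L^0(M)$ for convergence in measure \cite{Nels}. For $a\in L^0(M)$ and $\delta>0$, the singular number
$$\mu_\delta(a)=\inf\{\lambda\geq0:\ \tau(1_{(\lambda,\infty)}(|a|))\leq\delta\}$$
is finite. We have $\mu_{\delta+\delta'}(ab)\leq\mu_\delta(a)\mu_{\delta'}(b)$ and $\sup_\delta\mu_\delta(a)=\|a\|$. If $a\geq0$, then $\mu_\delta(a^n)=\mu_\delta(a)^n$ (see \cite{FaKo}).

Let $\fg=\fk\oplus\fp$ be a Cartan decomposition, $K$ the corresponding maximal compact subgroup and $o\in G/K$ the base point. The Killing form gives a distance $d$ on $G/K$, and we set $|x|=d(o,xo)$ for $x\in G$. Let $(e_i)$ be an orthonormal basis of $\fp$ adapted to the simple factors. For $X\in\fg$, let $D_X$ be the derivative along $t\mapsto xe^{tX}$, and let $D_i=D_{e_i}$. On right $K$-invariant functions, $\Delta=\sum_iD_i^2$ is the Laplacian of $G/K$. The symbol $D^\alpha$ stands for a product of $|\alpha|$ operators $D_X$, with $X$ taken from a fixed basis of $\fg$.

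\begin{lemma}\label{Lem-Initial}
There is a smooth map $h_0:G\to1+\fm$, with positive invertible values, such that
\begin{equation}\label{equiv}
h_0(\ga xk)=\pi(\ga)^{-*}h_0(x)\pi(\ga)^{-1}\qquad(\ga\in\Ga,\ k\in K)
\end{equation}
and $\sup_G\|h_0^{-1/2}(D^\alpha h_0)h_0^{-1/2}\|_\fm<\infty$ for $|\alpha|\geq1$. In particular, there is $c_0$ with
\begin{equation}\label{lip}
h_0(xy)\leq e^{c_0|y|}h_0(x)\qquad(x,y\in G).
\end{equation}
\end{lemma}
\begin{proof}
The word length of $\ga\in\Ga$ is at most $C(1+|\ga|)$. This is clear for cocompact lattices. For irreducible lattices of higher rank it is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}. Put $k_\ga=\pi(\ga)^{-*}\pi(\ga)^{-1}$. The identity
$$k_{\ga\ga'}-1=\pi(\ga)^{-*}(k_{\ga'}-1)\pi(\ga)^{-1}+(k_\ga-1)$$
shows that $\|k_\ga-1\|_\fm\leq Ce^{C|\ga|}$.

Let $w(y)=\|\Ad y\|^{-N}$, for a $K$-invariant Hilbert--Schmidt norm and $N$ large. Then $|D^\alpha w|\leq C_\alpha w$. Set
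$$p_\ga(x)=\frac{w(\ga^{-1}x)}{\sum_{\ga'\in\Ga}w(\ga'^{-1}x)},\qquad h_0=\sum_{\ga\in\Ga}p_\ga k_\ga .$$
The series for $h_0-1$ converges in $\fm$, locally uniformly with all its derivatives, and (\ref{equiv}) holds. Since $|D^\alpha p_\ga|\leq C_\alpha p_\ga$, we have $\pm D^\alpha h_0\leq C_\alpha h_0$. This gives (\ref{lip}) and the bound in operator norm, which suffices if $\tau(1)=1$. If $\Ga$ is cocompact, the bound in $\fm$ holds because the norm in question is a continuous function on $\Ga\backslash G$.
\end{proof}

Let $\B^k$ be the Banach space of $C^k$ maps $u:G\to\fm$, with self-adjoint values, which transform as in (\ref{equiv}) and satisfy
$$\|u\|_{(k)}=\max_{|\alpha|\leq k}\ \sup_G\|h_0^{-1/2}(D^\alpha u)h_0^{-1/2}\|_\fm<\infty .$$
A \emph{metric} is a map $h$ such that $h-h_0\in\bigcap_k\B^k$ and $h\geq\delta h_0$ for some $\delta>0$.

Let $\A$ be the algebra of smooth maps $\xi:G\to\fm$ such that $\xi(\ga x)=\pi(\ga)\xi(x)\pi(\ga)^{-1}$ and all $h_0^{1/2}(D^\alpha\xi)h_0^{-1/2}$ are bounded in $\fm$. On products of two elements of $\A$ we have the trace
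$$\T(\xi)=\int_{\Ga\backslash G}\tau(\xi(x))\,dx,$$
where $dx$ is the invariant probability measure. By invariance of $dx$, we have $\T(D_X\xi\cdot\zeta)=-\T(\xi\cdot D_X\zeta)$.

A metric $h$ defines an involution, an inner product and a norm on $\A$:
$$\xi^\dagger=h^{-1}\xi^*h,\qquad\langle\xi,\zeta\rangle=\T(\xi^\dagger\zeta),\qquad\|\xi\|_\infty=\sup_G\|h^{1/2}\xi h^{-1/2}\|.$$
We write $\|\xi\|_2=\langle\xi,\xi\rangle^{1/2}$. For elements of $\A$, the words self-adjoint and unitary refer to $\dagger$. For $X\in\fg$, set
$$\theta(X)=\tfrac12h^{-1}D_Xh\in\A,\qquad\nabla_X=D_X+\ad\theta(X).$$
Each $\theta(X)$ is self-adjoint, and $\theta$ vanishes on $\fk$. Differentiating $\xi^\dagger$ gives
\begin{equation}\label{dagger}
(D_X\xi)^\dagger=D_X(\xi^\dagger)+2[\theta(X),\xi^\dagger].
\end{equation}
Hence $\nabla_X$ is a derivation which commutes with $\dagger$, and it can be integrated by parts like $D_X$. The Maurer--Cartan equation for $h^{-1}dh$ gives, for $X,Y\in\fg$,
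\begin{equation}\label{structure}
\begin{gathered}
\nabla_X\theta(Y)-\nabla_Y\theta(X)=\theta([X,Y]),\\
[\nabla_X,\nabla_Y]=\nabla_{[X,Y]}-\ad[\theta(X),\theta(Y)].
\end{gathered}
\end{equation}
In particular $D_Z\theta(Y)=\theta([Z,Y])$ for $Z\in\fk$, and
$$S(X,Y)=\nabla_X\theta(Y)\qquad(X,Y\in\fp)$$
is symmetric in $X$ and $Y$. We write $\theta_i=\theta(e_i)$, $\nabla_i=\nabla_{e_i}$, $S_{ij}=S(e_i,e_j)$ and $\|S\|_2^2=\sum\|S_{ij}\|_2^2$. The \emph{tension} of $h$ is
$$\nu=\sum_iS_{ii}=\sum_iD_i\theta_i .$$
It is self-adjoint and right $K$-invariant. For self-adjoint $\psi\in\A$, put
$$J(\psi)=\sum_i\left(\|\nabla_i\psi\|_2^2+\|[\theta_i,\psi]\|_2^2\right).$$

We compare two metrics by means of the function
$$g(s)=\log\frac{s^{1/2}+s^{-1/2}}2\qquad(s>0).$$
It is non-negative, vanishes only at $1$, and tends to infinity at $0$ and $\infty$. For matrices, $\tr g(h^{-1}h')$ is the $S$-divergence studied in \cite{Sra}. The next lemma is a variant of a computation of Donaldson and Simpson \cite{Simp}.

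\begin{lemma}\label{Lem-Compare}
Let $h$ and $h'$ be smooth curves of positive invertible elements of $1+\fm$, and let $D$ be the derivative in the parameter. Put
$$\theta=\tfrac12h^{-1}Dh,\quad\theta'=\tfrac12h'^{-1}Dh',\quad s=h^{-1}h',\quad\psi=(s-1)(s+1)^{-1}.$$
Let $\nabla=D+\ad\theta$ and $|\xi|_2^2=\tau(\xi^\dagger\xi)$, where $\dagger$ is defined by $h$. Then
\begin{itemize}
\item[(i)] $D\,\tau(g(s))=\tau(\psi(\theta'-\theta))$;
\item[(ii)] $4\,\tau(D\psi\cdot(\theta'-\theta))\geq|\nabla\psi|_2^2+|[\theta,\psi]|_2^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The element $s$ is positive for the involution of $h$, and also for that of $h'$. We have $Ds=2(s\theta'-\theta s)$ and $2sg'(s)=\psi$. This proves (i).

Let $D^+=D+2\ad\theta$ and $v=D^+s$. Then $\theta'-\theta=\frac12s^{-1}v$. Since $\psi=1-2(1+s)^{-1}$, equation (\ref{dagger}) gives
$$(D\psi)^\dagger=D^+\psi=2(1+s)^{-1}v(1+s)^{-1}.$$
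Let $L$ and $R$ be left and right multiplication by $s$. They are commuting positive operators for $|\cdot|_2$. With the corresponding inner product, we obtain
\begin{align*}
\tau(D\psi\cdot(\theta'-\theta))&=\big\langle v,\ L^{-1}(1+L)^{-1}(1+R)^{-1}v\big\rangle\\
&\geq\big\langle v,\ (1+L)^{-2}(1+R)^{-2}v\big\rangle=\tfrac14|D^+\psi|_2^2 .
\end{align*}
Finally, $D^+\psi=\nabla\psi+[\theta,\psi]$ is the sum of a self-adjoint and a skew-adjoint element. This proves (ii).
\end{proof}

\section{An inequality of Matsushima type}\label{S:Mats}

In this section and the next, constants depend only on $G$. The homomorphism does not appear explicitly, and $\pi$ denotes the usual number. The following inequality goes back to Matsushima \cite{Mats}, and its non-linear form to \cite{MSY,JoYa}. We include a proof.

\begin{proposition}\label{Pro-Mats}
For every metric, $\|S\|_2\leq C\|\nu\|_2$.
\end{proposition}

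\begin{lemma}\label{Lem-Weights}
Assume that $\fg$ is simple. View $\fk$ as a subspace of the skew-symmetric matrices on $\fp$, with the inner product $\tr(\omega^t\omega')$. Let $(\omega_q)$ be an orthonormal basis of the orthogonal complement of $\fk$. There is $m<1/2$ such that, for every real symmetric matrix $z$,
$$\sum_q\tr(\omega_q^tz\omega_qz)\leq\tfrac12(\tr z)^2-(\tfrac12-m)\tr(z^2).$$
\end{lemma}
\begin{proof}
The same sum over an orthonormal basis of all skew-symmetric matrices equals $\frac12((\tr z)^2-\tr(z^2))$. The sum over an orthonormal basis $(Z_p)$ of $\fk$ equals $\langle\Omega z,z\rangle$, where $\Omega=\sum_pZ_p\otimes Z_p$ acts on $\fp\otimes\fp$. Let $m$ be the largest square norm of a weight of $\fk$ on $\fp_\CC$. It suffices to show that $\Omega\geq-m$ and that $m<1/2$.

Let $V_\lambda$ and $V_{\lambda'}$ be irreducible constituents of $\fp_\CC$. A constituent of $V_\lambda\otimes V_{\lambda'}$ has highest weight $\lambda+\mu$, where $\mu$ is a weight of $V_{\lambda'}$. Let $\varrho$ be half the sum of the positive roots of $\fk$, and let $c(\lambda)=(\lambda,\lambda+2\varrho)$ be the Casimir eigenvalue. On this constituent, $-2\Omega$ acts by
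$$c(\lambda+\mu)-c(\lambda)-c(\lambda')=2(\lambda,\mu)+c(\mu)-c(\lambda')\leq2(\lambda,\mu)\leq2m.$$
So $\Omega\geq-m$.

The non-zero eigenvalues of a skew-symmetric matrix come in opposite pairs. Hence $m\leq1/2$, and equality holds only if $\fk$ contains a matrix of rank two. For $\mathfrak{sp}(n,1)$, $n\geq2$, the weights of $\fp$ are $\pm\eps_i\pm\eps$ and $m=(n+1)/4n$. For $\mathfrak f_4^{-20}$, the space $\fp$ is the spin module of $\mathfrak{spin}(9)$ and $m=1/4$.

Assume now that the real rank is at least two. Suppose that some $Z\in\fk$ maps $X$ to $Y$ and $Y$ to $-X$, for orthonormal $X,Y\in\fp$, and vanishes on $\{X,Y\}^\perp$. Let $\fa$ be a Cartan subspace containing $X$, and let $\fa'=\fa\cap X^\perp$. Since $[Z,\fa]\perp\fa$, we have $Y\perp\fa$. So $Z$ commutes with $\fa'$, and hence so does $Y=[Z,X]$. The element $k=e^{\pi Z}$ acts on $\fa$ as the reflection fixing $\fa'$.

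If a restricted root $\beta$ is non-zero on $\fa'$, its root space $\fp_\beta\subset\fp$ is orthogonal to $X$ and $Y$. It is therefore fixed by $k$, so $k\beta=\pm\beta$, and it follows that $\beta(X)=0$. Thus every restricted root vanishes on $\fa'$ or on $X$. This contradicts the irreducibility of the root system.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{Pro-Mats}.}
Let $X,Y,U,V\in\fp$. Integration by parts and (\ref{structure}) give
\begin{multline}\label{bochner}
\langle S(X,U),S(Y,V)\rangle-\langle S(Y,U),S(X,V)\rangle
=-\T\big(\theta(U)\,[\nabla_X,\nabla_Y]\theta(V)\big)\\
=\big\langle[\theta(X),\theta(Y)],[\theta(U),\theta(V)]\big\rangle-\big\langle\theta(U),\theta([[X,Y],V])\big\rangle .
\end{multline}
Fix a simple factor $\fg_a=\fk_a\oplus\fp_a$. Let the indices run over the basis of $\fp_a$, and put $\nu_a=\sum_iS_{ii}$. If a skew-symmetric matrix $\omega$ is orthogonal to $\fk_a$, then $\sum\omega_{ij}[e_i,e_j]=0$. Contracting (\ref{bochner}) with $\omega\otimes\omega$, we get
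$$2\sum\omega_{ij}\omega_{kl}\langle S_{ik},S_{jl}\rangle=\Big\|\sum\omega_{ij}[\theta_i,\theta_j]\Big\|_2^2\geq0 .$$
Sum this over the $\omega_q$, and apply Lemma~\ref{Lem-Weights} to each coordinate of $(S_{ij})$ in an orthonormal basis of self-adjoint elements. The result is
$$(1-2m)\sum_{e_i,e_j\in\fp_a}\|S_{ij}\|_2^2\leq\|\nu_a\|_2^2 .$$
For two different factors, (\ref{bochner}) with $U=X=e_i$ and $V=Y=e_j$ gives
$$\sum_{e_i\in\fp_a,\ e_j\in\fp_b}\|S_{ij}\|_2^2\leq\langle\nu_a,\nu_b\rangle .$$
Adding these inequalities proves the proposition.\hfill$\blacksquare$

\section{Proof of Theorem~\ref{Main}: An integrality estimate}\label{S:Integral}

Fix a metric $h$ and a simple factor of $\fg$. Using the $\mathfrak{sl}_2$-triple of a restricted root, choose non-zero $X,Y\in\fp$ in this factor with
$$[X,[X,Y]]=Y,\qquad[Y,[Y,X]]=X.$$
Then $Z=[X,Y]\in\fk$ satisfies $[Z,X]=-Y$ and $[Z,Y]=X$. Put $a=\theta(X)$ and $b=\theta(Y)$, and let $\alpha_\lambda(\xi)=e^{i\lambda a}\xi e^{-i\lambda a}$.

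For self-adjoint $\xi\in\A$, $U\in\fg$ and $\lambda\geq0$, we have Duhamel's formula
$$\nabla_Ue^{i\lambda\xi}=i\int_0^\lambda e^{it\xi}(\nabla_U\xi)e^{i(\lambda-t)\xi}\,dt .$$
In particular, $\|\nabla_Ue^{\pm i\lambda\xi}\|_2\leq\lambda\|\nabla_U\xi\|_2$.

The next lemma says that the spectrum of $a$ is close to $\frac12\ZZ$. The size of $a$ does not enter the bound.

\begin{lemma}\label{Lem-Integral}
We have $\|e^{4\pi ia}-1\|_2\leq C\|S\|_2$.
\end{lemma}
\begin{proof}
Let $w=e^{2\pi ia}$ and $v=w-w^\dagger$. Since $w^2-1=wv$, we have to estimate $\|v\|_2$.

\step{First step} We compute $D_Zw$. By (\ref{structure}),
$$[\nabla_X,\nabla_Y]a=-b+[a,[a,b]].$$
In other words,
$$\Theta:=b-[a,[a,b]]=\nabla_YS(X,X)-\nabla_XS(Y,X).$$
The function $\beta(\lambda)=\alpha_\lambda(b)$ satisfies $\beta+\beta''=\alpha_\lambda(\Theta)$. The function $1-\cos\lambda$ vanishes to second order at $0$ and $2\pi$. So two integrations by parts give
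$$\int_0^{2\pi}\beta(\lambda)\,d\lambda=\int_0^{2\pi}(1-\cos\lambda)\,\alpha_\lambda(\Theta)\,d\lambda .$$
Since $D_Za=-b$, Duhamel's formula yields
\begin{equation}\label{DZw}
D_Zw=-i\int_0^{2\pi}(1-\cos\lambda)\,e^{i\lambda a}\,\Theta\,e^{i(2\pi-\lambda)a}\,d\lambda .
\end{equation}

\step{Second step} Let $\xi\in\A$ satisfy $\|\xi\|_\infty\leq2$ and $\|\nabla_X\xi\|_2+\|\nabla_Y\xi\|_2\leq C\|S\|_2$. We claim that
$$|\langle\xi,D_Zw\rangle|\leq C\|S\|_2^2.$$
By (\ref{DZw}), it suffices to bound $\T(\zeta\Theta)$ for $\zeta=e^{i(2\pi-\lambda)a}\xi^\dagger e^{i\lambda a}$. We have $\|\nabla_X\zeta\|_2+\|\nabla_Y\zeta\|_2\leq C\|S\|_2$, and
$$\T(\zeta\Theta)=-\T(\nabla_Y\zeta\cdot S(X,X))+\T(\nabla_X\zeta\cdot S(Y,X)).$$
The claim follows from the Cauchy--Schwarz inequality.

\step{Third step} Let $R_\varphi$ be right translation by $e^{\varphi Z}\in K$. It preserves $\dagger$ and $\T$, and $R_\varphi a=a\cos\varphi-b\sin\varphi$. Hence $R_\pi w=w^\dagger$, so that $v=-\int_0^\pi R_\varphi D_Zw\,d\varphi$. Therefore
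$$\|v\|_2^2=-\int_0^\pi\langle R_{-\varphi}v,\ D_Zw\rangle\,d\varphi .$$
The element $R_{-\varphi}v=2i\sin\big(2\pi(a\cos\varphi+b\sin\varphi)\big)$ satisfies the assumptions of the second step. Thus $\|v\|_2^2\leq C\|S\|_2^2$.
\end{proof}

\begin{proposition}\label{Pro-Key}
Let $\psi\in\A$ be self-adjoint and right $K$-invariant, with $\|\psi\|_\infty\leq1$. Then
$$|\T(\psi\nu)|\leq C\left(\|\nu\|_2\,J(\psi)^{1/2}+\|\nu\|_2^2\right).$$
\end{proposition}
\begin{proof}
Let $u=e^{4\pi ia}$. We evaluate $I=\T(\psi(\nabla_Xu)u^\dagger)$ in two ways. By Duhamel's formula,
$$I=i\int_0^{4\pi}\T\big(\alpha_{-\lambda}(\psi)\,S(X,X)\big)\,d\lambda .$$
Since $\|\alpha_{-\lambda}(\psi)-\psi\|_2\leq\lambda\|[a,\psi]\|_2$, it follows that
$$|I-4\pi i\,\T(\psi S(X,X))|\leq C\|S\|_2\,J(\psi)^{1/2}.$$
On the other hand, integration by parts gives
$$I=-\T\big(\nabla_X\psi\cdot(u-1)\big)+\T\big(\psi(\nabla_Xu)(u^\dagger-1)\big).$$
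By Lemma~\ref{Lem-Integral}, $|I|\leq C(\|S\|_2J(\psi)^{1/2}+\|S\|_2^2)$. Hence the same bound holds for $|\T(\psi S(X,X))|$.

The quadratic form $U\mapsto\T(\psi S(U,U))$ is $K$-invariant, and $K$ acts irreducibly on the part of $\fp$ in our simple factor. So $\T(\psi S(X,X))$ is a fixed positive multiple of the trace of this form on that part. Summing over the simple factors and using Proposition~\ref{Pro-Mats} finishes the proof.
\end{proof}

\begin{corollary}\label{Cor-Two}
Let $h$ and $h'$ be metrics with tensions $\nu$ and $\nu'$. Let $\eps=\T(\nu^2)^{1/2}$ and $\eps'=\T(\nu'^2)^{1/2}$. Put $s=h^{-1}h'$ and $\psi=(s-1)(s+1)^{-1}$. Then
$$|\T(\psi\nu)|\leq C\eps(\eps+\eps').$$
\end{corollary}
\begin{proof}
The element $\psi\in\A$ is right $K$-invariant. For both metrics it is self-adjoint and of norm at most $1$. Set
$$Q=\T(\psi(\nu-\nu'))=\sum_i\T\big(D_i\psi\cdot(\theta_i'-\theta_i)\big).$$
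Lemma~\ref{Lem-Compare}(ii) gives $J(\psi)\leq4Q$. Exchanging $h$ and $h'$ changes the sign of $\psi$ and leaves $Q$ unchanged. So we also have $J'(\psi)\leq4Q$, where $J'$ is defined by $h'$. By Proposition~\ref{Pro-Key},
$$|\T(\psi\nu)|\leq C(\eps Q^{1/2}+\eps^2),\qquad|\T(\psi\nu')|\leq C(\eps'Q^{1/2}+\eps'^2).$$
Adding these inequalities shows that $Q\leq C(\eps+\eps')^2$. Substituting this into the first one proves the claim.
\end{proof}

\section{Proof of Theorem~\ref{Main}: The heat flow}\label{S:Flow}

From now on, constants may also depend on $\pi$. Consider the equation $\partial_th=2h\nu$, that is,
\begin{equation}\label{flow}
\partial_th=\Delta h-N(h),\qquad N(h)=\sum_i(D_ih)\,h^{-1}(D_ih).
\end{equation}

\begin{proposition}\label{Pro-Flow}
There is a smooth family of metrics $(h_t)_{t\geq0}$ which starts at $h_0$ and solves (\ref{flow}). The function $\eps(t)=\T(\nu_t^2)^{1/2}$ is non-increasing, and $\int_0^\infty\eps(t)^2\,dt<\infty$.
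\end{proposition}
\begin{proof}
For a map $u$ on $G$, write $[u]=\sup_G\|h_0^{-1/2}uh_0^{-1/2}\|$, with the operator norm. Let $[Du]=\max_i[D_iu]$.

\step{First step} We prove local existence. Let $p_t$ be the heat kernel of $G/K$, and let $P_tu(x)=\int_Gp_t(y)u(xy)\,dy$. For $t\leq1$, we have the Gaussian bound
$$p_t(y)+t^{1/2}|\mathrm{grad}\,p_t(y)|\leq Ct^{-\dim\fp/2}e^{-|y|^2/Ct}$$
(see \cite{CLY}). Moving from $x$ to $xy$ changes the norms defining $\B^k$ by a factor at most $C_ke^{C_k|y|}$, by (\ref{lip}) and the growth of $\Ad y$. Hence
\begin{equation}\label{smoothing}
\|P_tu\|_{(k)}+t^{1/2}\|P_tu\|_{(k+1)}\leq C_k\|u\|_{(k)}\qquad(0<t\leq1).
\end{equation}
In the same way, $[DP_tu]\leq Ct^{-1/2}[u]$.

With $u=h-h_0$, equation (\ref{flow}) becomes
$$u_t=\int_0^tP_{t-\lambda}\big(\Delta h_0-N(h_0+u_\lambda)\big)\,d\lambda .$$
On the open set where $h_0+u\geq\delta h_0$ for some $\delta>0$, the map $u\mapsto N(h_0+u)$ is locally Lipschitz from $\B^{k+1}$ to $\B^k$. So Picard iteration gives a unique local solution in each $\B^{k+1}$.

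Suppose that, on a bounded time interval, $[Dh_t]$ is bounded and $\delta h_0\leq h_t\leq\delta^{-1}h_0$. Then $\|N(h_t)\|_{(k)}\leq C(1+\|u_t\|_{(k+1)})$, where $C$ depends for $k\geq1$ on a bound for $\|u_t\|_{(k)}$. By (\ref{smoothing}), Gronwall's lemma and induction on $k$, all the norms $\|u_t\|_{(k)}$ stay bounded. Thus we have a smooth family of metrics on a maximal interval $[0,t_*)$. To see that $t_*=\infty$, it suffices to prove the two bounds just assumed when $t_*$ is finite.

\step{Second step} We estimate $\nu$. Differentiating the definitions gives
$$\partial_t\theta_i=D_i\nu+2[\theta_i,\nu],\qquad\partial_t\nu=\sum_i\big(\nabla_i^2\nu-[\theta_i,[\theta_i,\nu]]\big).$$
The first equation gives $\frac d{dt}\sum_i\T(\theta_i^2)=-2\eps(t)^2$. Hence $\eps^2$ is integrable on $[0,t_*)$.

The second equation reads $\partial_t\nu=\sum_\partial\partial^2\nu$, where $\partial$ runs over the derivations $\nabla_j$ and $i\ad\theta_j$. These commute with $\dagger$. For even $p$, we get
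$$\frac d{dt}\T(\nu^p)=-p\sum_\partial\Big\langle\partial\nu,\ \sum_{j=0}^{p-2}\nu^j(\partial\nu)\nu^{p-2-j}\Big\rangle\leq0,$$
because $\sum_{j}x^jy^{p-2-j}=(x^{p-1}-y^{p-1})/(x-y)$ is non-negative on $\RR^2$. Taking $p=2$ shows that $\eps$ is non-increasing. Letting $p\to\infty$ shows that $\|\nu_t\|_\infty\leq\|\nu_0\|_\infty$. Therefore $\pm\partial_th\leq Ch$, and
\begin{equation}\label{C0}
e^{-C|t-t'|}h_{t'}\leq h_t\leq e^{C|t-t'|}h_{t'} .
\end{equation}

\step{Third step} Assume that $t_*<\infty$. We show that $y(t)=[Dh_t]$ is bounded. By (\ref{flow}) and the second step, $[\Delta h_t]\leq C_1(1+y(t)^2)$ on $[0,t_*)$. The identity $u=P_ru-\int_0^rP_\lambda\Delta u\,d\lambda$ gives
$$[Du]\leq C_2\big(r^{-1/2}[u]+r^{1/2}[\Delta u]\big)\qquad(0<r\leq1).$$
By (\ref{C0}), we can fix $t_0<t_*$ such that $[h_t-h_{t_0}]\leq(16C_1C_2^2)^{-1}$ for $t_0\leq t<t_*$. If $y(t)\geq(4C_1C_2)^{-1}$, apply the last inequality with $u=h_t-h_{t_0}$ and $r^{-1/2}=4C_1C_2\,y(t)$. We obtain
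$$y(t)\leq\tfrac14y(t)+\tfrac14y(t)+C(t_0).$$
So $y$ is bounded. Together with (\ref{C0}), this contradicts the maximality of $t_*$.
\end{proof}

For two metrics, let $\Phi(h,h')=\T(g(h^{-1}h'))$. The estimate of Section~\ref{S:Integral} now gives the convergence of the flow.

\begin{proposition}\label{Pro-Cauchy}
For $0\leq t\leq t'$, we have $\Phi(h_t,h_{t'})\leq C\int_t^{t'}\eps(\lambda)^2\,d\lambda$.
\end{proposition}
\begin{proof}
Keep $t'$ fixed, and let $\psi_\lambda$ be associated with the pair $(h_\lambda,h_{t'})$ as in Corollary~\ref{Cor-Two}. Lemma~\ref{Lem-Compare}(i), applied to the time derivative, gives
$$\frac d{d\lambda}\Phi(h_\lambda,h_{t'})=-\T(\psi_\lambda\nu_\lambda).$$
For $\lambda\leq t'$ we have $\eps(t')\leq\eps(\lambda)$. So, by Corollary~\ref{Cor-Two}, the right hand side is at most $C\eps(\lambda)^2$ in absolute value. Since $\Phi(h_{t'},h_{t'})=0$, the claim follows by integration.
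\end{proof}

\section{Proof of Theorem~\ref{Main}: The limit metric}\label{S:Limit}

For a relatively compact open set $B\subset G$, consider the algebra $M_B=L^\infty(B)\overline\otimes M$ with the trace $\int_B\tau$. By Proposition~\ref{Pro-Cauchy} and Chebyshev's inequality, the families $(h_t)$ and $(h_t^{-1})$ are bounded in measure in $M_B$. For the same reason, $h_t^{-1/2}h_{t'}h_t^{-1/2}$ tends to $1$ in measure as $t,t'\to\infty$. Now
$$h_{t'}-h_t=h_t^{1/2}\big(h_t^{-1/2}h_{t'}h_t^{-1/2}-1\big)h_t^{1/2},$$
and there is a similar formula for the inverses. So $(h_t)$ and $(h_t^{-1})$ converge in $L^0(M_B)$.

Along a suitable sequence of times, $h_t(x)$ and $h_t(x)^{-1}$ therefore converge in $L^0(M)$ for almost every $x\in G$. We obtain a measurable map $f$ on $G$ whose values are positive invertible elements of $L^0(M)$. It transforms as in (\ref{equiv}).

\begin{lemma}\label{Lem-Geodesic}
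For every $Y\in\fp$ and almost every $x\in G$,
$$f(xe^Y)=f(x)f(xe^{-Y})^{-1}f(x).$$
\end{lemma}
\begin{proof}
Fix $t$ and $x$. For $\lambda\in[-1,1]$, let $c(\lambda)=h_t(xe^{\lambda Y})$, and let $c_\pm=c(\pm1)$. Consider the curve with the same endpoints
$$\tilde c(\lambda)=c_-^{1/2}\big(c_-^{-1/2}c_+c_-^{-1/2}\big)^{(1+\lambda)/2}c_-^{1/2}.$$
Its logarithmic derivative $\tilde c^{-1}D\tilde c$ is constant. The point $m_t(x)=\tilde c(0)$ satisfies $m_tc_-^{-1}m_t=c_+$.

Apply Lemma~\ref{Lem-Compare} to $c$ and $\tilde c$. It shows that $\varphi(\lambda)=\tau(g(c^{-1}\tilde c))$ satisfies
$$\varphi''(\lambda)\geq-|\psi|_2\,|S(Y,Y)(xe^{\lambda Y})|_2 .$$
Moreover $|\psi|_2^2\leq2\varphi$, since $\tanh^2\leq2\log\cosh$. As $\varphi(\pm1)=0$, it follows that
$$\max\varphi\leq C\int_{-1}^1|S(Y,Y)(xe^{\lambda Y})|_2^2\,d\lambda .$$
Integrating over $\Ga\backslash G$ and using Proposition~\ref{Pro-Mats}, we get
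$$\int_{\Ga\backslash G}\tau\big(g(h_t(x)^{-1}m_t(x))\big)\,dx\leq C|Y|^4\eps(t)^2 .$$
The right hand side tends to $0$. Hence $m_t$ tends to $f$ in every $L^0(M_B)$. We can now pass to the limit in the relation $m_tc_-^{-1}m_t=c_+$.
\end{proof}

\begin{lemma}\label{Lem-Bounded}
For every $Y\in\fp$ and almost every $x\in G$, we have $f(xe^Y)\leq e^{c_0|Y|}f(x)$.
\end{lemma}
\begin{proof}
Let $q=f(x)^{-1/2}f(xe^Y)f(x)^{-1/2}$. By Lemma~\ref{Lem-Geodesic} and induction,
$$q^n=f(x)^{-1/2}f(xe^{nY})f(x)^{-1/2}\qquad(n\geq1).$$
Fix $\delta>0$. The function $\kappa=\mu_\delta(h_0^{-1/2}fh_0^{-1/2})$ is finite almost everywhere and $\Ga$-invariant. By (\ref{lip}),
$$\mu_{3\delta}(q)^n\leq\mu_\delta(f(x)^{-1/2})^2\,\|h_0(x)\|\,e^{c_0n|Y|}\,\kappa(xe^{nY}).$$
By the Poincar\'e recurrence theorem on $\Ga\backslash G$, for almost every $x$ the sequence $\kappa(xe^{nY})$ has a bounded subsequence. Hence $\mu_{3\delta}(q)\leq e^{c_0|Y|}$. Letting $\delta$ tend to $0$ proves the lemma.
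\end{proof}

We can now finish the proof of Theorem~\ref{Main}. View $f$ as a map on $G/K$, and let $s_y$ be the geodesic symmetry at $y\in G/K$.

\step{First step} We make $f$ bounded and continuous. By Lemma~\ref{Lem-Bounded} and Fubini's theorem,
$$e^{-c_0d(y,z)}f(y)\leq f(z)\leq e^{c_0d(y,z)}f(y)$$
for almost every pair $(y,z)$. Fix $y_0$ such that this holds for $y=y_0$ and almost every $z$. Let $T_0=f(y_0)^{1/2}$.

The map $F_0=T_0^{-1}fT_0^{-1}$ takes its values in $GL(M)$ almost everywhere. On each bounded set it satisfies a Lipschitz inequality in norm for almost all pairs of points. So it agrees almost everywhere with a continuous map, still denoted by $F_0$, whose values are positive and invertible. Put
$$T=F_0(o)^{1/2}T_0,\qquad F=F_0(o)^{-1/2}F_0F_0(o)^{-1/2},\qquad\pi'(\ga)=T\pi(\ga)T^{-1}.$$
Then $F(o)=1$. By continuity and Lemma~\ref{Lem-Geodesic}, for all $y,z\in G/K$ and $\ga\in\Ga$,
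\begin{equation}\label{F}
F(s_yz)=F(y)F(z)^{-1}F(y),\qquad F(\ga z)=\pi'(\ga)^{-*}F(z)\pi'(\ga)^{-1}.
\end{equation}

\step{Second step} We construct a representation of $\fg$. For $Y\in\fp$, let $\eta(Y)=-\frac12\log F(e^Yo)$. The map $\eta$ is continuous, and (\ref{F}) gives $\eta(nY)=n\eta(Y)$ for $n\in\ZZ$. So $\eta$ is homogeneous.

Let $W(Y,U)$ be the odd Lie series defined by $e^{2W}=e^Ye^{2U}e^Y$. Its first terms are
$$W(Y,U)=Y+U-\tfrac16[Y,[Y,U]]+\tfrac13[U,[U,Y]]+\cdots .$$
For small $Y,U\in\fp$, we have $e^{W(Y,U)}o=e^Ye^Uo$. Also $e^Y$ acts on $G/K$ as $s_ys_o$, with $y=e^{Y/2}o$. So (\ref{F}) gives
$$\eta(W(Y,U))=W(\eta(Y),\eta(U)).$$
The terms of first order show that $\eta$ is linear. The terms of bidegree $(2,1)$ then show that $\eta([Y,[Y,U]])=[\eta(Y),[\eta(Y),\eta(U)]]$. It follows that the trilinear map
$$(X,Y,U)\mapsto\eta([X,[Y,U]])-[\eta(X),[\eta(Y),\eta(U)]]$$
is alternating. By the Jacobi identity, it is zero.

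Let $\tilde\fp\subset\fg\oplus M$ be the graph of $\eta$. Then $\tilde\fg=\tilde\fp+[\tilde\fp,\tilde\fp]$ is a finite dimensional Lie algebra, and it maps onto $\fg=\fp+[\fp,\fp]$. The kernel lies in $[\tilde\fp,\tilde\fp]$ and commutes with $\tilde\fp$, so it is central. The algebra $\tilde\fg$ is perfect, because $[\fk,\fp]=\fp$. Since central extensions of $\fg$ split, the kernel is zero. Thus $\eta$ extends to a homomorphism of Lie algebras $\fg\to M$. It is self-adjoint on $\fp$ and skew-adjoint on $\fk$.

\step{Third step} We construct $\rho$ and $\sigma$. The compact form $\fk+i\fp$ acts through $\eta$ by bounded skew-adjoint operators. This gives a norm continuous unitary representation of a simply connected compact group. Its weights are bounded, so only finitely many irreducible representations occur in it. Hence $\eta(\fg)$ generates a finite dimensional unital $*$-algebra $R\subset M$.

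Since the algebraic group is simply connected, $\eta$ integrates to a homomorphism $\rho:G\to GL(R)$, whose image spans $R$. The operators in $\rho(K)$ are unitary. The Cartan decomposition then gives $F(xo)=\rho(x)^{-*}\rho(x)^{-1}$, and hence
$$F(xz)=\rho(x)^{-*}F(z)\rho(x)^{-1}\qquad(x\in G,\ z\in G/K).$$
Let $\sigma(\ga)=\rho(\ga)^{-1}\pi'(\ga)$. Comparing with (\ref{F}), we find that
$$\sigma(\ga)^{-*}F(z)\sigma(\ga)^{-1}=F(z)\qquad\text{for all}\quad z\in G/K.$$
Taking $z=o$ shows that $\sigma(\ga)$ is unitary. Therefore $\sigma(\ga)$ commutes with every $F(z)$, hence with $\eta(\fp)$, and hence with $\rho(G)$. It follows that $\sigma$ is a homomorphism, and $T\pi(\ga)T^{-1}=\rho(\ga)\sigma(\ga)$. This proves Theorem~\ref{Main}.\hfill$\blacksquare$

\begin{remark}\label{Rem-Sub}
Assume that $\tau(1)=1$. Let $A\subset M$ be a unital von Neumann subalgebra such that $\pi(\ga)^*A\pi(\ga)=A$ for all $\ga\in\Ga$. Then $h_0$ and all the Picard iterates take their values in $A$. So $T\in L^0(A)$ and $\rho(G)\subset A$.
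\end{remark}

\section{Deducing the corollaries from Theorem~\ref{Main}}\label{S:Cor}

We use the following character rigidity theorem. It was proved in \cite{Bekka} for $SL_n(\ZZ)$; for the general case see \cite{Pete} and \cite[Theorem C]{BoHo}.

\medskip\noindent
{\it Let $\Ga$ be an irreducible lattice in $G$, and assume that all simple factors of $G$ have real rank at least two. An indecomposable normalized central positive definite function on $\Ga$ is either the normalized character of a finite dimensional irreducible unitary representation, or vanishes outside $Z(\Ga)$.}

\medskip
Let $T,\rho,\sigma$ be as in Theorem~\ref{Main}. The span of $\rho(G)$ is of the form $R=\bigoplus_j\End(V_j)$, where the $V_j$ are finitely many irreducible representations of $G$.

\medskip\noindent{\bf Proof of Corollary~\ref{Cor-Factor}.}
The span of $\pi(\Ga)$ is dense in $L^2(M)$, hence in $L^0(M)$. Conjugation by $T$ is a homeomorphism of $L^0(M)$. So the von Neumann algebra $N$ generated by $R$ and $\sigma(\Ga)$ is dense in $L^0(M)$. As $L^0(N)$ is closed and $L^0(N)\cap M=N$, we get $N=M$.

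The centre of $R$ is therefore central in $M$. Hence $R=\End(V)$ and $M\cong\End(V)\otimes\sigma(\Ga)''$. In particular $\sigma(\Ga)''$ is a factor, so $\tau\circ\sigma$ is indecomposable.

If $M$ is infinite dimensional, then $\tau\circ\sigma$ vanishes outside $Z(\Ga)$. On $Z(\Ga)$ it is a character $\chi$. The normalized trace of $L(\Ga)p_\chi$ gives the same function on $\Ga$. So $\sigma(\ga)\mapsto\lambda_\Ga(\ga)p_\chi$ extends to an isomorphism from $\sigma(\Ga)''$ onto $L(\Ga)p_\chi$.\hfill$\blacksquare$

\medskip\noindent{\bf Proof of Corollary~\ref{Cor-Trace}.}
We may replace $A$ by its weak closure $M$ in the GNS representation of $\tau$. If $a$ and $TaT^{-1}$ both belong to $M$, they have the same trace. Indeed, by polar decomposition we may assume that $T\geq0$. Then $e_nae_n$ and $e_nTaT^{-1}e_n$ are conjugate in $e_nMe_n$, where $e_n=1_{[1/n,n]}(T)$, and $e_n\to1$.

Let $z_j$ be the unit of $\End(V_j)$. Since $\sigma(\Ga)$ commutes with $R$, we obtain
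$$\tau(\pi(\ga))=\sum_j\frac{\tr(\ga|V_j)}{\dim V_j}\,\tau(z_j\sigma(\ga)).$$
Each function $\tau(z_j\sigma(\cdot))$ is central and positive definite, so it is an integral of indecomposable ones. By Property (T), $\Ga$ has only countably many finite dimensional irreducible unitary representations $U_l$ \cite{Wang}. Character rigidity now gives the formula, with the representations $V_j\otimes U_l$.\hfill$\blacksquare$

\begin{corollary}\label{Cor-Cocycle}
Let $\Ga$ act on a standard probability space $\Omega$, preserving the measure. Let $N$ be a finite von Neumann algebra with separable predual. Let $\alpha:\Ga\times\Omega\to GL(N)$ be a measurable cocycle such that each $\alpha(\ga,\cdot)$ is essentially bounded. There are measurable families of invertible elements $T_\omega\in L^0(N)$ and of continuous homomorphisms $\rho_\omega:G\to GL(N)$ with finite dimensional span, and a cocycle $c:\Ga\times\Omega\to U(N)$, such that almost everywhere
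$$T_{\ga\omega}\,\alpha(\ga,\omega)\,T_\omega^{-1}=c(\ga,\omega)\rho_\omega(\ga)\qquad\text{and}\qquad c(\ga,\omega)\rho_\omega=\rho_{\ga\omega}\,c(\ga,\omega).$$
\end{corollary}
\begin{proof}
Let $A=L^\infty(\Omega)\overline\otimes N$ and $M=A\rtimes\Ga$. Apply Theorem~\ref{Main} to $\pi(\ga)=u_\ga\alpha(\ga,\cdot)$. By Remark~\ref{Rem-Sub}, $T\in L^0(A)$ and $\rho(G)\subset A$. Hence $\sigma(\ga)=u_\ga c(\ga,\cdot)$ with $c(\ga,\cdot)\in U(A)$. The two formulas express that $T\pi T^{-1}=\sigma\rho$ and that $\sigma$ commutes with $\rho$.
\end{proof}

\section{The case of a semi-finite trace}\label{S:Semi}

Sections~\ref{S:Metrics} to \ref{S:Limit} also prove the first assertion of Theorem~\ref{Semi}. It remains to locate $\rho$.

Let $\mathcal K$ be the set of all $a\in L^0(M)$ such that $\tau(1_{(\delta,\infty)}(|a|))<\infty$ for every $\delta>0$. This is a closed two-sided ideal of $L^0(M)$ which contains $\fm$. Since $h_t(x)-1\in\fm$, we have $f(y)-f(z)\in\mathcal K$ for almost all $y$ and $z$. By continuity, $F(z)-1\in\mathcal K$ for every $z$. Hence $\eta(\fg)\subset\mathcal K$.

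The ideal of the finite dimensional algebra $R$ generated by $\eta(\fg)$ has a unit $p$. This projection belongs to $\mathcal K$, so $\tau(p)<\infty$. It commutes with $\rho(G)$ and $\sigma(\Ga)$, and $\rho$ is trivial on $1-p$.

Finally, let $M$ be the algebra of all bounded operators on a Hilbert space $\H$, with its usual trace. Then $L^0(M)=M$, so $T$ is bounded with bounded inverse. The space $p\H$ is finite dimensional, and $T\pi T^{-1}$ is unitary on $(1-p)\H$. This completes the proof of Theorem~\ref{Semi}.\hfill$\blacksquare$

\end{document}
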